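# The capacities of the two-way channel and of the multiple-access channel with feedback are uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Directed information expresses the capacities of Shannon's two-way channel and of the multiple-access channel with feedback as limits over the block length. We prove that these limits cannot be evaluated. No algorithm approximates either sum capacity to within one bit, or any other fixed constant, even for memoryless deterministic channels with two users. Consequently, neither problem has a single-letter or finite-letter solution with computable cardinality bounds. The proof constructs a channel on which every nearly optimal adaptive code contains a family of permutations obeying prescribed local rules. It then applies the undecidability theorem behind the refutation of the Aldous–Lyons conjecture.

## 1. Introduction

### 1.1 The question

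A *deterministic two-user channel* is a function $h:\mathcal A\times\mathcal B\to\mathcal Y$ between finite sets, given by its table. Alice and Bob hold independent uniform messages $M_1,M_2$. At time $i$ they send $A_i(M_1,Y^{i-1})$ and $B_i(M_2,Y^{i-1})$, and both observe $Y_i=h(A_i,B_i)$.

- In the **two-way channel** [2], each user decodes the other's message from $Y^n$ and their own message.
- In the **multiple-access channel with feedback** [3], a receiver decodes both messages from $Y^n$.

Let $C_{\rm TW}(h)$ and $C_{\rm FB}(h)$ be the respective sum capacities under vanishing average error. Clearly $C_{\rm FB}\le C_{\rm TW}$. Logarithms are to base 2.

Kramer [5] characterized both capacities by Massey's directed information [4]. In particular,
$$C_{\rm FB}(h)=\sup_n D_n(h),\qquad D_n(h)=\max_{p(a^n\|y^{n-1})\,p(b^n\|y^{n-1})}\frac1n I\big((A,B)^n\to Y^n\big).\tag{1}$$
Permuter, Kim and Weissman [1] showed that directed information is also the value of causal side information in gambling. If $Y_i$ is the winner of a race decided by the actions of two agents, then $D_n$ is the largest possible gain in growth rate from seeing those actions before betting.

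The central question about such formulas is whether the limit can be replaced by a computable expression, as Shannon did for a single sender. For the two-way channel this goes back to 1961. Körner [6] raised the question of single-letter characterizations in general.

### 1.2 Results

**Theorem 1.** There is an algorithm that, given a Turing machine $\mathcal T$ and an integer $k\ge1$, outputs a deterministic two-user channel $h$ with the following properties. Put $R=\lfloor\log|\mathcal Y|\rfloor$.

1. If $\mathcal T$ halts, then $C_{\rm FB}(h)\ge R$ for every $k$, even with zero-error codes.
2. If $\mathcal T$ does not halt, then $C_{\rm TW}(h)\le R-k$ for all sufficiently large $k$.

By a *finite-letter expression* we mean an algorithm that assigns to each $h$ a feasible optimization problem
$$U(h)=\max\{\Phi_0(P):\ \Phi_1(P)\ge0,\dots,\Phi_r(P)\ge0\}.$$
Here $P$ is the joint law of finitely many variables with specified finite alphabets. Each $\Phi_j$ is built from entries of $P$, entropies of its marginals and rational constants, using $+,-,\times,\min,\max$. The number of channel letters, the number of auxiliary variables and their cardinalities may depend on $h$ in any computable way. Markov, independence and dependence-balance constraints all have this form.

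**Corollary 2.** Let $C$ be $C_{\rm TW}$ or $C_{\rm FB}$, and fix an integer $c\ge1$.

- **(a)** No algorithm computes $C(h)$ to within $c$ bits for every $h$.
- **(b)** If a finite-letter expression satisfies $U(h)\ge C(h)$ for all $h$, then $\sup_h\,(U(h)-C(h))=\infty$. In particular, no finite-letter expression equals $C$.
- **(c)** No computable block length $n(h)$ satisfies $D_{n(h)}(h)\ge\sup_nD_n(h)-c$ for all $h$.

These impossibility results pass to general noisy channels and to full capacity regions, which contain our problem as a special case. The alphabets are finite but unbounded. We make no claim about any one small channel, such as the binary multiplying channel.

### 1.3 Previous work

Inner bounds for these channels include those of Shannon [2], Cover and Leung [7] and Han [8]. Outer bounds include those of Shannon, of Zhang, Berger and Schalkwijk [9], and of Hekstra and Willems [10]. By Corollary 2(b), no finite-letter refinement of the outer bounds can be tight in general.

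Earlier negative results use something that our model lacks.

- **Channel memory.** Elkouss and Pérez-García [11] proved that the capacity of finite-state channels is uncomputable. Results for finite-state channels with feedback are in [12, 13]. Agarwal [14] ruled out a class of finite-letter formulas for channels with memory and asked whether uncomputability holds for memoryless networks.
- **Unboundedly many terminals or variables.** Li [15], Kühne and Yashfe [16] and Yashfe [17] proved that exact feasibility problems in network coding and for entropy regions are undecidable. Undecidability of an exact problem does not by itself exclude approximation.
- **Entanglement.** Leditzky, Alhejji, Levin and Smith [18] obtained undecidability for multiple-access channels with entangled senders.

To my knowledge, Theorem 1 is the first proof that the capacity of a classical memoryless network cannot be approximated by any algorithm.

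### 1.4 Idea of the proof

Our channel lets Alice *deposit* a point $x$. In return she learns a tag $f(x)$, where $f$ is a function chosen by Bob, as in an authentication code. Later they can *redeem* the point by presenting $x$, the tag and $f$. The channel then publishes $f$ and most of $x$. It also requires certain unpublished labels of different points to agree.

The channel remembers nothing, and the users are free to collude. Even so, we show that a nearly optimal code must in effect redeem each deposit exactly once. This defines permutations of the time axis, and the labels force local relations among them.

The converse uses the dependence-balance idea of [10], auxiliary receivers in the spirit of [19], and the linearity test of Blum, Luby and Rubinfeld [20] with its Fourier analysis [21]. We prove what we need of these. The only deep external input is Theorem A below.

## 2. An undecidable scheduling problem

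Let $S$ be a finite set, $K$ a finite subset of the free group on $S$, and $\mathcal D$ a family of subsets of $K$. In an action of the free group on a nonempty finite set, call a point $v$ *good* if $\{w\in K:wv=v\}\in\mathcal D$.

**Theorem A** (Bowen, Chapman, Lubotzky and Vidick [22]; Bowen, Chapman and Vidick [23]). From a Turing machine $\mathcal T$ one can compute $(S,K,\mathcal D)$ with these properties. If $\mathcal T$ halts, some finite action has only good points. Otherwise there is $\varepsilon>0$ such that, in every finite action, at least an $\varepsilon$ fraction of the points are not good.

This is the main theorem of [23] composed with the reduction from tailored games to subgroup tests in [22]. A subgroup test is a distribution on finitely many pairs $(K,\mathcal D)$. We take the conjunction of those with positive probability.

We convert this to a form suited to causal communication. A **system** consists of *ports* $1,\dots,d$ and finitely many *clauses*. A clause is a nonempty list of *literals*. A literal is a triple $(a,b,c)$ of distinct ports, and all literals of one clause have the same $b$.

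Given bijections $\rho_1,\dots,\rho_d$ of a set, the literal $(a,b,c)$ *holds at* $j$ if
$$\rho_c\rho_a j=\rho_bj.$$
A clause holds at $j$ if one of its literals does.

- An **exact schedule** consists of bijections $\rho_p$ of $V\times\mathbb Z$, with $V$ finite and nonempty, such that all clauses hold everywhere. Each $\rho_p$ must increase the second coordinate by an amount between $1$ and some constant $\Delta$.
- An **$\varepsilon$-schedule** consists of permutations $\rho_p$ of some $[n]=\{1,\dots,n\}$ such that, at all but $\varepsilon n$ points $j$, every clause holds and $\rho_pj>j$ for all $p$.

**Proposition 3.** From $\mathcal T$ one can compute a system with at least two literals. If $\mathcal T$ halts, it has an exact schedule. Otherwise, for some $\varepsilon>0$, it has no $\varepsilon$-schedule.

*Proof.* Take $(S,K,\mathcal D)$ from Theorem A. Use the letters $S\sqcup\bar S\sqcup\{t,y\}$, where $\bar S$ is a set of formal inverses. Each letter will denote a bijection, and words act from right to left. Write each $w\in K\cup\{1\}$ as a word, with formal inverse $\bar w$.

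Put $N=2|K|+1$ and $r=N+2\max|w|$. For $k\in[N]$ define equations at a point $j$:
$$\mathrm{Fix}(w):\ t^{r-|w|}wj=t^rj,\qquad \mathrm{Col}(w,k):\ t^{r-2|w|-k}\,\bar wywj=t^rj.$$
Impose these conditions at $j$.

1. $txj=xtj$ for every letter $x$.
2. $\bar xxj=t^2j$ for every $x\in S$.
3. There is a map $k:K\cup\{1\}\to[N]$ such that $D=\{w\in K:k(w)=k(1)\}$ belongs to $\mathcal D$, every $\mathrm{Col}(w,k(w))$ holds, and $\mathrm{Fix}(w)$ holds for every $w\in D$.

Condition 3 is a positive Boolean combination of equations with the same right side. Put it in conjunctive normal form. (If no map $k$ has $D\in\mathcal D$, use the single equation $t^{r+1}j=t^rj$ instead.) We now have a list of disjunctions of equations between nonempty words, each disjunction having a common right side.

To obtain a system, add a letter $o$, append it on the right of every word, and make every letter a port. For each occurrence of a word $x_e\cdots x_1o$, counting a common right side once, put $p_0=o$ and create new ports $p_1,\dots,p_e$. Add the one-literal clauses $\rho_{x_i}\rho_{p_{i-1}}j=\rho_{p_i}j$. An equation with this word on the left becomes the literal $(p_{e-1},b,x_e)$, where $b$ is the last port of its right side. The three ports in every literal are distinct.

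Suppose $\mathcal T$ halts, and take an action on $V$ with only good points. Greedy colouring gives $\chi:V\to[N]$ with $\chi(wv)\ne\chi(v)$ whenever $w\in K$ and $wv\ne v$. For $x\in S\sqcup\bar S$ put $x(v,\tau)=(xv,\tau+1)$, and put
$$t(v,\tau)=o(v,\tau)=(v,\tau+1),\qquad y(v,\tau)=(v,\tau+\chi(v)).$$
Conditions 1–3 hold, with $k(w)=\chi(wv)$. Defining the remaining ports by composition gives an exact schedule.

Conversely, take an $\varepsilon$-schedule. Permutations preserve counting measure. So an identity that holds outside $O(\varepsilon n)$ points keeps this property when composed with fixed words in the permutations and their inverses. In particular, conditions 1–3 hold outside $O(\varepsilon n)$ points.

Let the free group act by $\sigma_x=t^{-1}x$ for $x\in S$. By conditions 1 and 2, outside $O(\varepsilon n)$ points $j$,
$$\mathrm{Fix}(w)\iff\sigma_wj=j,\qquad \mathrm{Col}(w,k)\iff y\sigma_wj=t^k\sigma_wj,$$
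and also $tj<t^2j<\dots<t^{r+1}j$. At such a point take $k$ and $D$ from condition 3. Every $w\in D$ fixes $j$. If $w\in K\setminus D$ fixed $j$, then $t^{k(w)}j=yj=t^{k(1)}j$, which is impossible. Hence all but $O(\varepsilon n)$ points are good. If $\mathcal T$ does not halt, this contradicts Theorem A for small $\varepsilon$. ∎

## 3. The channel

Fix a system with $d$ ports and $\Gamma$ clauses. Number all occurrences of literals $1,\dots,g$, where $g\ge2$. Put
$$m=2g+1,\qquad Q=m(m+d).$$
Elements $\kappa\in[m]$ are called *colours*. Let $s$ be a positive multiple of $Q$. From now on, constants in $O(\cdot)$ depend only on the system.

### 3.1 Parameters and tags

Let $L=s^6$, $\mathbb F=\mathrm{GF}(2^L)$ and $\zeta=(m+1)L$. Define
$$w_\kappa=L-(m+1-\kappa)s^5,\qquad W=\sum_\kappa w_\kappa,$$
$$\theta_{p,\kappa}=1+\frac{\kappa}{Q}\quad(\kappa\le m-2),\qquad \theta_{p,m-1}=1+\frac{m-2+p}{Q},$$
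$$v_{p,1}=0,\qquad v_{p,\kappa+1}=v_{p,\kappa}+\theta_{p,\kappa}s^5.$$
The $v_{p,\kappa}$ are integers in $[0,L]$. Fix $\mathbb F_2$-subspaces $V_{p,\kappa}\subseteq\mathbb F$ of these dimensions.

For $x\in\mathbb F^m$, let $\nu(x)=\big(1,(x_\kappa)_\kappa,(x_\kappa x_{\kappa'})_{\kappa<\kappa'}\big)$. Let $\mathcal F_p$ be the $\mathbb F_2$-space of functions $f:\mathbb F^m\to\mathbb F^{m+1}$ of the form
$$f(x)=\big(\langle q,\nu(x)\rangle,\ \beta_1+\beta_1'x_1,\ \dots,\ \beta_m+\beta_m'x_m\big).$$
Here $q$ is any vector over $\mathbb F$, $\beta_\kappa\in\mathbb F$, and $\beta'_\kappa\in V_{p,\kappa}$. Put $N_p=\log|\mathcal F_p|$.

**Lemma 4.** Let $X\subseteq\mathbb F^m$ be nonempty. Let $r$ be the rank of $\nu(X)$, let $D$ be the set of coordinates that are not constant on $X$, and put $\operatorname{cl}X=\{x:\nu(x)\in\operatorname{span}\nu(X)\}$.

- **(a)** The functions in $\mathcal F_p$ have exactly $2^{\zeta+(r-1)L+\sum_{\kappa\in D}v_{p,\kappa}}$ restrictions to $X$, each arising equally often.
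- **(b)** Points of $\operatorname{cl}X$ agree with the points of $X$ outside $D$. If $|D|\le1$, then $r=|D|+1$.
- **(c)** If $|D|\ge2$, then $\log|\operatorname{cl}X|\le1+L\min(r-2,m)$.

*Proof.* (a) Restriction is linear. The first component has $2^{rL}$ restrictions. The component $\beta_\kappa+\beta'_\kappa x_\kappa$ has $2^{L+v_{p,\kappa}}$ restrictions if $\kappa\in D$, and $2^L$ otherwise.

(b) Constancy of a coordinate is a linear relation among the entries of $\nu$, so it passes to the span. On a line parallel to an axis, $\nu$ is affine and injective.

(c) The vectors of the span with first entry $1$ form an affine space of dimension $r-1$. For distinct $\kappa,\kappa'\in D$, the entries $\xi_\kappa,\xi_{\kappa'}$ are nonconstant affine functions on it. So $\xi_\kappa\xi_{\kappa'}-\xi_{\kappa\kappa'}$ is a polynomial of degree exactly two on this space. It vanishes on $\nu(\operatorname{cl}X)$, and by the Schwartz–Zippel lemma it has at most $2|\mathbb F|^{r-2}$ zeros. Also $|\operatorname{cl}X|\le|\mathbb F|^m$. ∎

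### 3.2 Definition of $h_s$

Since $w_\kappa+s^4\le L$, we can fix injections that encode a *payload* of $w_\kappa$ bits and a *label* of $s^4$ bits as the $\kappa$-th coordinate of a point of $\mathbb F^m$.

**Bob's input** consists of two functions $f_p,f'_p\in\mathcal F_p$ for each port $p$.

**Alice's input** consists of:

- for each port $p$, payloads $u_p,u'_p\in\prod_\kappa\{0,1\}^{w_\kappa}$ and vectors $z_p,z'_p\in\mathbb F^{m+1}$;
- for each clause $\gamma$, an *opened* literal and a *closed* literal of $\gamma$, and two $s^4$-bit words $\mathrm{new}^\gamma,\mathrm{end}^\gamma$;
- for each literal $\ell$, an $s^4$-bit word $\mathrm{mid}_\ell$.

For a literal $\ell$ of $\gamma$, put $\mathrm{new}_\ell=\mathrm{new}^\gamma$ if $\ell$ is opened, and $\mathrm{new}_\ell=0$ otherwise. Put $\mathrm{end}_\ell=\mathrm{end}^\gamma$ if $\ell$ is closed, and $\mathrm{end}_\ell=0$ otherwise.

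For each port, the channel forms a *deposited point* $x_p$ with payloads $u_p$ and a *redeemed point* $x'_p$ with payloads $u'_p$. For the literal numbered $\ell$, with ports $(a,b,c)$, the labels in coordinate $2\ell$ are as follows. All other labels are zero.

| port $p$ | label in $x_p$ | label in $x'_p$ |
|---|---|---|
| $a$ | $\mathrm{new}_\ell$ | $\mathrm{mid}_\ell$ |
| $b$ | $\mathrm{new}_\ell$ | $\mathrm{end}_\ell$ |
| $c$ | $\mathrm{mid}_\ell$ | $\mathrm{end}_\ell$ |

**The output** consists of:

- the vectors $e_p=z_p+f_p(x_p)$ for all $p$;
- a bit $G$, equal to $1$ exactly when $z'_p=f'_p(x'_p)$ for all $p$;
- if $G=1$, also every $f'_p$, $u'_p$ and $\mathrm{end}^\gamma$.

Put
$$R_1=d(W+\zeta)+\Gamma s^4,\qquad R_2=\sum_pN_p,\qquad R=R_1+R_2.$$
The output alphabet has $2^R+2^{d\zeta}$ symbols, so $R=\lfloor\log|\mathcal Y|\rfloor$.

### 3.3 Achievability

**Proposition 5.** If the system has an exact schedule, then zero-error codes achieve $C_{\rm FB}(h_s)\ge R$.

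*Proof.* Index channel uses by $V\times\mathbb Z$, in order of the second coordinate, which we call the *layer*. In layers $1,\dots,T-\Delta$, Alice fills $u_p,z_p,\mathrm{new}^\gamma$ with fresh message bits, and Bob does the same with $f_p$. In all other layers these variables are zero. At every use $j$, Alice opens in each clause a fixed literal that holds at $j$.

At use $i$, for each port $p$ and with $j=\rho_p^{-1}i$, the users set
$$u'_p(i)=u_p(j),\qquad z'_p(i)=e_p(j)-z_p(j),\qquad f'_p(i)=f_p(j).$$
For each literal $\ell$ with ports $(a,b,c)$, Alice sets $\mathrm{mid}_\ell(i)=\mathrm{new}_\ell(\rho_a^{-1}i)$. In each clause $\gamma$, with common port $b$, she closes the literal opened at $\rho_b^{-1}i$ and sets $\mathrm{end}^\gamma(i)=\mathrm{new}^\gamma(\rho_b^{-1}i)$.

We claim that $x'_p(i)=x_p(\rho_p^{-1}i)$. This is immediate except for the label in row $c$ of the table. There we need $\mathrm{new}_\ell(j)=\mathrm{new}_\ell(j')$ for $j=\rho_b^{-1}i$ and $j'=\rho_a^{-1}\rho_c^{-1}i$. If $\ell$ is opened at either point, it holds there, and so $j=j'$. Otherwise both words are zero. The claim follows, and hence $G=1$ always.

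Uses in layers $\le0$ do not depend on the messages, so only layers $1,\dots,T$ need to be transmitted. Their outputs contain every message-bearing $f_p$, $u_p$ and $\mathrm{new}^\gamma$. These determine every $x_p$, and then $z_p=e_p-f_p(x_p)$. The sum rate is $R(T-\Delta)/T$, which tends to $R$. ∎

Sections 4–6 prove the converse.

**Proposition 6.** If $s$ is sufficiently large and $C_{\rm TW}(h_s)\ge R-s^3$, then the system has an $O(1/s)$-schedule.

## 4. An inequality for arbitrary codes

Assume the hypothesis of Proposition 6. By Fano's inequality, there is a code of some length $n$ with sum rate at least $R-s^3-1$ and
$$H(M_1|M_2,Y^n)\le n,\qquad H(M_2|M_1,Y^n)\le n.\tag{2}$$
Fix this code, and write $M=(M_1,M_2)$.

For a fixed input of Bob, the output has at most $2^{R_1+1}$ values. For a fixed input of Alice it has at most $2^{R_2+1}$ values, by Lemma 4(a). So (2) gives $H(M_j)\le n(R_j+2)$. Combining this with the sum rate,
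$$H(M_j)\ge nR_j-O(ns^3)\qquad(j=1,2).\tag{3}$$

We repeatedly bound a conditional entropy by the expected logarithm of the number of possible values. Revealing whether an exceptional event occurred costs at most one bit.

### 4.1 Colourings and conversations

A *position* is a pair $\alpha=(p,i)\in\mathcal J=[d]\times[n]$. A **colouring** is a random map $\omega:\mathcal J\to[m]$. It may be correlated with $M$ in any way, and all our estimates are uniform over colourings.

Let $Z$ consist of $\omega$, all the bits $G_i$, and the opened and closed literals at all times. Then $H(Z)=O(n)$.

Let $\hat f_i=(f'_{p,i})_p$ and $\hat u_i=(u'_{p,i})_p$ if $G_i=1$, and let both be blank otherwise. Let $J_i$ list:

- the words $\mathrm{end}^\gamma$ at time $i$, if $G_i=1$;
- for each $p$, the labels of $x_{p,i}$ in all coordinates other than $\omega_{p,i}$.

Consider the following imaginary conversation about a run of the code. First $Z$ is made public. Then, for $i=1,\dots,n$:

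1. Bob announces $\hat f_i$.
2. Alice announces $\hat u_i$, $J_i$, and the payloads of each $x_{p,i}$ in all coordinates other than $\omega_{p,i}$. This places $x_{p,i}$ on a known line parallel to axis $\omega_{p,i}$.
3. Bob announces the restriction of each $f_{p,i}$ to that line.
4. Alice announces each $e_{p,i}$.

Let $\Pi_i$ be everything public before round $i$, including $Z$, and put $\Pi_i^+=(\Pi_i,\hat f_i)$. Note that $\Pi_i$ determines $Y^{i-1}$. Hence every announcement is a function of the speaker's message and what is already public. This has two consequences.

First, (2) gives $H(M_1)\le H(\Pi_{n+1}|M_2)+n$. Bob's announcements contribute nothing to the chain-rule expansion of the right side. Thus
$$H(M_1)\le\sum_{X\text{ announced by Alice}}H(X\mid\text{everything public before }X)+O(n).\tag{4}$$
The symmetric bound holds for Bob.

Second, if Bob announces $X$ when $\Pi$ is public, then
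$$I(M_1;M_2|\Pi,X)=I(M_1;M_2|\Pi)-I(M_1;X|\Pi).$$
The symmetric identity holds for Alice. Telescoping gives
$$\sum_iI(M_1;\hat f_i|\Pi_i)\le I(M_1;M_2|Z)\le H(Z)=O(n).\tag{5}$$

### 4.2 The response to a colouring

Using fresh randomness, draw a list $\Xi_i$ of $s^3$ independent samples from the conditional law of $A_i$ given $\Pi_i^+$. Given $\Pi_i^+$, the list is independent of the messages and of all colourings under consideration. When several colourings are compared, their samples are drawn independently in this way.

Let $X_{p,i}$ be the set of redeemed points at port $p$ in these samples. Let $r_{p,i}$ and $D_{p,i}$ be as in Lemma 4. Define the **response** $F=F(\omega)$ by
$$F_{p,i}=\begin{cases}\kappa&\text{if }G_i=1\text{ and }D_{p,i}=\{\kappa\},\\0&\text{otherwise.}\end{cases}$$
The joint law of $(M,\omega,F(\omega))$ depends only on the law of $(M,\omega)$.

Call time $i$ *missed* if the true point $x'_{p,i}$ lies outside $\operatorname{cl}X_{p,i}$ for some $p$. Given $\Pi_i^+$, the true input and the samples are i.i.d. In any list of vectors in a space of dimension $O(1)$, only $O(1)$ lie outside the span of the others. By symmetry,
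$$\Pr(i\text{ is missed})=O(s^{-3}).\tag{6}$$
Lemma 4(b) gives the property of responses that we will use:

> **(P)** If $i$ is not missed and $F_{p,i}\ne0$, then every coordinate of $x'_{p,i}$ other than $F_{p,i}$ can be read from $\Xi_i$.

**Lemma 7.** Let $1+\frac1{2Q}\le\mu\le1+\frac1m$. Put $\varphi_p(\kappa)=\mu w_\kappa-v_{p,\kappa}$ for $\kappa\in[m]$, and $\varphi_p(0)=L$. Every colouring satisfies
$$\mathbb E\sum_{p,i}\big[\varphi_p(\omega_{p,i})-\varphi_p(F_{p,i})\big]\le\mu\Big(\sum_iH(J_i|\Pi_i^+,\Xi_i)-n\Gamma s^4\Big)+O(ns^3).\tag{7}$$
In particular, the left side is at most $O(ns^4)$.

*Proof.* Define $\mathsf a_{p,i}$ and $\mathsf b_{p,i}$ as follows, writing $r=r_{p,i}$ and $D=D_{p,i}$.

| case | $\mathsf a_{p,i}$ | $\mathsf b_{p,i}$ |
|---|---|---|
| $G_i=0$ | $0$ | $0$ |
| $G_i=1$, $D=\emptyset$ | $0$ | $N_p-\zeta$ |
| $G_i=1$, $D=\{\kappa\}$ | $w_\kappa$ | $N_p-\zeta-L-v_{p,\kappa}$ |
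| $G_i=1$, $\lvert D\rvert\ge2$ | $L\min(r-2,m)$ | $N_p-\zeta-(r-1)L$ |

In every case,
$$\mu\,\mathsf a_{p,i}+\mathsf b_{p,i}\le N_p-\zeta-L+\varphi_p(F_{p,i}).\tag{8}$$
For the last row this uses $\mu\min(r-2,m)-(r-2)\le(\mu-1)m\le1$.

The samples are conditionally i.i.d. given $(\Pi_i,\hat f_i)$, and $A_i$ is a function of $(M_1,\Pi_i)$. Therefore
$$I(\hat f_i;\Xi_i|\Pi_i)\le s^3I(\hat f_i;A_i|\Pi_i)\le s^3I(\hat f_i;M_1|\Pi_i).$$
If $G_i=1$, every sample passes the tag check against $\hat f_i$, because $G_i$ is part of the conditioning. So $\Xi_i$ reveals the restriction of $f'_{p,i}$ to $X_{p,i}$. Lemma 4(a) and (5) now give
$$\sum_iH(\hat f_i|\Pi_i)\le\mathbb E\sum_{p,i}\mathsf b_{p,i}+O(ns^3).$$

The variable $\hat u_i$ has $O(s^6)$ bits. So Lemma 4(b,c) and (6) give
$$H(\hat u_i|\Pi_i^+)=H(\hat u_i|\Pi_i^+,\Xi_i)\le\mathbb E\sum_p\mathsf a_{p,i}+O(s^3).$$
Similarly, $H(J_i|\Pi_i^+)=H(J_i|\Pi_i^+,\Xi_i)$.

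At a position of colour $\kappa$, Alice's remaining announcements take at most $W-w_\kappa+\zeta$ bits. Bob's restriction takes $\zeta+L+v_{p,\kappa}$ bits, by Lemma 4(a). Thus (4) and its counterpart for Bob give
$$H(M_1)\le\mathbb E\sum_{p,i}\big(\mathsf a_{p,i}+W-w_{\omega_{p,i}}+\zeta\big)+\sum_iH(J_i|\Pi_i^+,\Xi_i)+O(ns^3),$$
$$H(M_2)\le\mathbb E\sum_{p,i}\big(\mathsf b_{p,i}+\zeta+L+v_{p,\omega_{p,i}}\big)+O(ns^3).$$
Add $\mu$ times the first inequality to the second, and apply (8) and (3). This gives (7). The last assertion holds because $J_i$ has $O(s^4)$ bits. ∎

## 5. Every nearly optimal code contains permutations

Write $\overline\Pr$ for probability when a position $\alpha\in\mathcal J$ is also chosen uniformly and independently. For random functions on $\mathcal J$, write $U\approx U'$ if $\overline\Pr(U_\alpha\ne U'_\alpha)=O(1/s)$. We use the same notation for random subsets, through their indicator functions.

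**Lemma 8.**

- **(a)** Every colouring has $\overline\Pr(F(\omega)_\alpha=0)=O(1/s)$.
- **(b)** $F(\omega)\approx\omega$ if $\omega$ is a fixed constant colouring. The same holds for the *threshold colourings*, which for some $q\in[d]$ give colour $m$ to ports $p\le q$ and colour $m-1$ to the other ports.
- **(c)** Any two jointly distributed colourings satisfy
$$\overline\Pr\big(F(\omega)_\alpha\ne F(\tilde\omega)_\alpha\big)\le\overline\Pr(\omega_\alpha\ne\tilde\omega_\alpha)+O(1/s).$$

*Proof.* (a) Take $\mu=1+1/m$. Then $\varphi_p(\kappa)=\mu L+O(s^5)$ for every colour, while $\varphi_p(0)=L$. So the left side of (7) is at least
$$dn\big[(L/m)\,\overline\Pr(F_\alpha=0)-O(s^5)\big].$$
It is at most $O(ns^4)$, and $L=s^6$.

(b) We have $\varphi_p(\kappa+1)-\varphi_p(\kappa)=(\mu-\theta_{p,\kappa})s^5$ for $1\le\kappa<m$. Take $\mu=1+(k-\frac12)/Q$ with $1\le k\le m+d-1$. For large $s$, each $\varphi_p$ has a unique maximizer on $\{0,\dots,m\}$, which wins by at least $s^5/(2Q)$.

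If $k\le m-1$, the maximizer is $k$. If $k=m-1+q$ with $q\ge1$, it is $m$ for $p\le q$ and $m-1$ for $p>q$. These cases cover all the stated colourings. Colour every position by its maximizer. Then (7) gives $s^5\,\overline\Pr(F_\alpha\ne\omega_\alpha)=O(s^4)$.

(c) Run the two conversations together, round by round. Inequality (4) still holds. Alice now withholds a payload of the deposited point only at positions where the two colours agree. Bounding all labels by $O(s^4)$ bits per round and using $w_\kappa=L-O(s^5)$, we get
$$H(M_1)\le\sum_iH(\hat u_i|\Pi_i^+,\tilde\Pi_i^+)+dn\big[W+\zeta-L\,\overline\Pr(\omega_\alpha=\tilde\omega_\alpha)\big]+O(ns^5).$$
We may add both sample lists to the conditioning without changing these entropies.

Suppose that time $i$ is missed in neither conversation and that both responses at $(p,i)$ are nonzero. If the responses differ, (P) determines all of $x'_{p,i}$. If they agree, at most $L$ bits remain. By (a) and (6),
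$$\sum_iH(\hat u_i|\Pi_i^+,\tilde\Pi_i^+)\le dnL\,\overline\Pr\big(F(\omega)_\alpha=F(\tilde\omega)_\alpha\big)+O(ns^5).$$
Combine the last two displays with (3), and divide by $dnL$. ∎

These three properties force the response to be a rearrangement of the colouring.

**Lemma 9.** There are permutations $\pi_1,\dots,\pi_d$ of $[n]$, which are functions of $M$, such that $\overline\Pr(\pi_pi\ge i)=O(1/s)$ and, for every colouring,
$$\overline\Pr\big(F(\omega)_{p,i}\ne\omega_{p,\pi_pi}\big)=O(1/s).\tag{9}$$

*Proof.* **Step 1: colour frequencies are preserved.** Compare $\omega$ with the constant colouring $\kappa$. Lemma 8(b,c) gives $\overline\Pr(F(\omega)_\alpha=\kappa)\ge\overline\Pr(\omega_\alpha=\kappa)-O(1/s)$. The left sides sum over $\kappa$ to at most $1$, so
$$\overline\Pr(F(\omega)_\alpha=\kappa)=\overline\Pr(\omega_\alpha=\kappa)+O(1/s).\tag{10}$$

**Step 2: responses commute with merging colours.** Let $\tau$ replace a colour $\kappa$ by another colour $\kappa'$ and fix everything else, including $0$. Write $F=F(\omega)$, $\tilde F=F(\tau\circ\omega)$ and $\eta=\overline\Pr(\omega_\alpha=\kappa)$.

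By Lemma 8(c), the event $\{F_\alpha\ne\tilde F_\alpha\}$ has probability at most $\eta+O(1/s)$. It contains both
$$\{F_\alpha=\kappa,\ \tilde F_\alpha\ne\kappa\}\quad\text{and}\quad\{\tilde F_\alpha=\kappa',\ F_\alpha\ne\kappa'\}.$$
By (10), each of these has probability at least $\eta-O(1/s)$. So the three events coincide up to probability $O(1/s)$. Also $\overline\Pr(\tilde F_\alpha=\kappa)=O(1/s)$. Hence $\tilde F\approx\tau\circ F$.

For a random set $X\subseteq\mathcal J$, colour $X$ by $1$ and its complement by $2$. Let $\Psi(X)$ be the set where the response to this colouring is $1$.

For $C\subseteq[m]$, the map sending $C$ to $1$ and its complement to $2$ is a composition of $O(1)$ merges. Indeed, merge within each class, and then rename the surviving colours using a spare colour. Thus
$$\Psi(\omega^{-1}(C))\approx F(\omega)^{-1}(C).\tag{11}$$
Given two random sets $X,X'$, use four colours for the four cells of their Venn diagram. Then (11) gives
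$$\Psi(X\triangle X')\approx\Psi(X)\,\triangle\,\Psi(X').\tag{12}$$

**Step 3: $\Psi$ is given by parities.** Let $X$ be a uniform subset of $\mathcal J$, independent of $M$. Define
$$g_{\alpha,M}(X)=\mathbb E\big[(-1)^{\mathbf 1\{\alpha\in\Psi(X)\}}\,\big|\,M,X\big]\in[-1,1].$$
For $\alpha=(p,i)$, this depends only on the part of $X$ at times before $i$. To see this, note that apart from the colours at times $\ge i$, everything in $\Pi_i^+$ is a function of $M$ and the earlier colours. The colours at times $\ge i$ are independent of these, so they do not affect the conditional law of $A_i$.

Expand $g_{\alpha,M}(X)=\sum_E\hat g_{\alpha,M}(E)(-1)^{|X\cap E|}$, where $E$ ranges over sets of positions at times before $i$. Apply (12) to independent uniform sets $X,X'$. Each of $X$, $X'$ and $X\triangle X'$ is uniform and independent of $M$, and their samples are drawn independently. Hence
$$1-O(1/s)\le\mathbb E\big[g_{\alpha,M}(X)\,g_{\alpha,M}(X')\,g_{\alpha,M}(X\triangle X')\big]=\mathbb E_{\alpha,M}\sum_E\hat g_{\alpha,M}(E)^3.$$
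Let $E_\alpha=E_\alpha(M)$ maximize $\hat g_{\alpha,M}$, with maximum value $\lambda\in[-1,1]$. By Parseval's identity, the sum of cubes is at most $\max(\lambda,0)$. Since $1-\lambda\le2(1-\max(\lambda,0))$, we get $\mathbb E\lambda\ge1-O(1/s)$. Equivalently,
$$\Psi(X)\approx\{\alpha:|X\cap E_\alpha|\text{ is odd}\}.\tag{13}$$

Now let $X$ be *any* random set, possibly depending on $M$. Take $X'$ uniform and independent of $(M,X)$. Both $X'$ and $X\triangle X'$ are uniform and independent of $M$, so both satisfy (13). By (12), so does $X$.

**Step 4: the parities have one term.** Let $X$ contain each position independently with probability $\eta$, independently of $M$. By (10) and (13),
$$\overline\Pr(|X\cap E_\alpha|\text{ is odd})=\eta+O(1/s).$$
For $\eta=\frac12$, the conditional probability of odd parity is $0$ if $E_\alpha$ is empty, and $\frac12$ otherwise. So $\overline\Pr(E_\alpha=\emptyset)=O(1/s)$. For $\eta=\frac14$, it is $\frac14$ if $|E_\alpha|=1$, and at least $\frac38$ if $|E_\alpha|\ge2$. So $\overline\Pr(|E_\alpha|\ne1)=O(1/s)$.

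Define $\pi(\alpha)$ by $E_\alpha=\{\pi(\alpha)\}$ when $E_\alpha$ is a singleton, and put $\pi(\alpha)=\alpha$ otherwise. Except with probability $O(1/s)$, the position $\pi(\alpha)$ is at an earlier time than $\alpha$. By (13) and (11),
$$\Psi(X)\approx\pi^{-1}(X)\quad\text{and}\quad F(\omega)\approx\omega\circ\pi$$
for all random sets $X$ and all colourings $\omega$.

**Step 5: $\pi$ nearly permutes each port.** Take $X=\pi(\mathcal J)$. Then $\Psi(X)\approx\mathcal J$, so (10) gives $\mathbb E|\pi(\mathcal J)|\ge(1-O(1/s))dn$.

Every threshold colouring satisfies $\omega\approx F(\omega)\approx\omega\circ\pi$. These colourings separate all ports, so $\pi$ changes the port with probability $O(1/s)$.

Keep one preimage of each point in the range of $\pi$, and discard those whose port is changed. Extend the resulting injection to a permutation within each port. This alters an expected $O(1/s)$ fraction of the values, and gives the required $\pi_p$. ∎

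## 6. The permutations satisfy the clauses

We now finish the proof of Proposition 6. Put $\rho_p=\pi_p^{-1}$. Fix a literal $\ell$, with ports $(a,b,c)$, in a clause $\gamma$. Define
$$\mathrm{Bad}_\ell=\{j\in[n]:\ \ell\text{ is opened at time }j\text{ and }\rho_c\rho_aj\ne\rho_bj\}.$$
This set is a function of $M$. We show that its expected size is $O(n/s)$.

The permutation $\psi=\pi_a\pi_c\rho_b$ has no fixed point in $\mathrm{Bad}_\ell$. The graph joining $j$ to $\psi j$ has degree at most two. So we can choose $U\subseteq\mathrm{Bad}_\ell$, as a function of $M$, with
$$|U|\ge|\mathrm{Bad}_\ell|/3,\qquad\psi(U)\cap U=\emptyset.$$

Define a colouring $\omega$ by giving colour $2\ell$ to the positions
$$(a,j),\quad(b,j),\quad(c,\rho_aj)\qquad(j\in U),$$
and colour $2\ell-1$ to all other positions.

Take $\mu=1+(2\ell-1)/Q$. Since $2\ell-1\le m-2$, this equals $\theta_{p,2\ell-1}$ for every $p$. So for large $s$, both colours $2\ell-1$ and $2\ell$ maximize every $\varphi_p$ on $\{0,\dots,m\}$. The left side of (7) is therefore nonnegative, and
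$$\sum_iH(J_i|\Pi_i^+,\Xi_i)\ge n\Gamma s^4-O(ns^3).\tag{14}$$

We next bound this sum from above. Call time $i$ *regular* if it is not missed and $F_{p,i}=\omega_{p,\pi_pi}$ for every $p$. By (6) and (9), the expected number of irregular times is $O(n/s)$.

The pair $(\Pi_i^+,\Xi_i)$ determines $U$, the responses at time $i$, and which words occur in $J_i$. At a regular time, consider the three kinds of word.

- **The mid words.** For a literal $\ell'\ne\ell$, no response equals $2\ell'$, so (P) determines $\mathrm{mid}_{\ell'}$. It also determines $\mathrm{mid}_\ell$ unless $F_{a,i}=2\ell$. In that case $\pi_ai\in U$, so $\omega_{c,i}=2\ell$, and $\mathrm{mid}_\ell$ does not occur in $J_i$.

- **The end words.** The end word of a clause is a label of two redeemed points, specified by its closed literal. By (P), it is determined unless that literal is $\ell$ and $F_{b,i}=F_{c,i}=2\ell$. This would mean that $j=\pi_bi\in U$ and $\psi j=\pi_a\pi_ci\in U$, contrary to the choice of $U$.

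- **The new words.** There are $\Gamma$ of these. If $i\in U$, then $\mathrm{new}^\gamma$ is placed only in coordinate $2\ell$ of $x_{a,i}$ and $x_{b,i}$. Both coordinates are withheld, so $\mathrm{new}^\gamma$ does not occur in $J_i$.

At a regular time, therefore, at most $\Gamma-\mathbf 1\{i\in U\}$ words of $s^4$ bits are undetermined. At an irregular time, $J_i$ has $O(s^4)$ bits. Hence
$$\sum_iH(J_i|\Pi_i^+,\Xi_i)\le s^4\big(n\Gamma-\mathbb E|U|\big)+O(ns^3).$$
Comparison with (14) gives $\mathbb E|U|=O(n/s)$, and so $\mathbb E|\mathrm{Bad}_\ell|=O(n/s)$.

Every clause has an opened literal at every time. So all clauses hold outside $\bigcup_\ell\mathrm{Bad}_\ell$. By Lemma 9, the expected number of $j$ with $\rho_pj\le j$ for some $p$ is also $O(n/s)$. Some value of $M$ therefore yields an $O(1/s)$-schedule. This proves Proposition 6. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** Compute the system of Proposition 3, and output the table of $h_s$ with $s=Qk$. If $\mathcal T$ halts, apply Proposition 5. Otherwise the system has no $\varepsilon$-schedule for some $\varepsilon>0$. Proposition 6 then gives $C_{\rm TW}(h_s)<R-s^3\le R-k$ for all large $k$. ∎

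**Proof of Corollary 2.** We first prove a stronger statement.

> **(∗)** No algorithm, on every input $h$, enumerates rational upper bounds on $C(h)$ at least one of which is at most $C(h)+c$.

Suppose such an algorithm exists. Given $\mathcal T$, run it in parallel on the channels of Theorem 1 for $k=1,2,\dots$. Stop when it lists a number below the value $R$ of the corresponding channel. Since $C_{\rm FB}\le C\le C_{\rm TW}$, this happens if and only if $\mathcal T$ does not halt. But the set of non-halting machines is not recursively enumerable. This proves (∗) for every $c$.

(a) Adding $c$ to an approximation within $c$ would contradict (∗) with the constant $2c$.

(b) The functions $\Phi_j$ are computable and have computable moduli of continuity on the probability simplex. Given a rational $\varepsilon>0$, choose a finite rational grid such that every $P$ has a grid point at which each $\Phi_j$ differs from $\Phi_j(P)$ by less than $\varepsilon$. Evaluate the $\Phi_j$ on the grid to within $\varepsilon$. Among the grid points whose evaluated constraints are all at least $-2\varepsilon$, take the largest evaluated objective and add $2\varepsilon$.

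The result is an upper bound on $U(h)$. By compactness it tends to $U(h)$ as $\varepsilon\to0$. If $U-C$ were nonnegative and bounded, these numbers would contradict (∗).

(c) For a deterministic channel, the directed information in (1) equals $H(Y^n)$. So $D_n(h)$ is the maximum of a computable continuous function over a finite product of simplices, and is computable from $(h,n)$. By (1), a computable $n(h)$ would approximate $C_{\rm FB}$ to within a constant, contradicting (a). ∎
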